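\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\hypersetup{hidelinks}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ty}{\mathsf t}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
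\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}^0}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\PS}{\mathrm{ps}}
\newcommand{\SC}{\mathrm{sc}}

\begin{document}

\title[Big $R=\T$ in the residually reducible case]{The big $R=\T$ theorem in the residually reducible case for all totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, $F$ a totally real field and $\bar\chi$ a totally odd mod $p$ character of its Galois group. We prove that the fixed-determinant pseudo-deformation ring of $\mathbf 1+\bar\chi$, for any finite set of ramified places, is isomorphic to a big Hecke algebra. This ring is reduced, $p$-torsion free and Gorenstein, and each of its irreducible components has dimension $1+2[F:\Q]$. No further condition is imposed on $F$, on the decomposition of $p$ in $F$, on $\bar\chi$ or on the tame places. The proof combines a connectedness theorem for the pseudo-deformation space with a patching argument in which a bound for the Gelfand--Kirillov dimension replaces the $p$-adic Langlands correspondence.
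\end{abstract}

\maketitle

\section{Introduction}

A big $R=\T$ theorem asserts that $p$-adic modular forms account for all deformations of a residual Galois representation, with no condition at $p$. For a reducible residual representation, the Galois side is a pseudo-deformation ring. Mazur's obstruction theory does not apply to such a ring directly, so even a lower bound for the dimensions of its components is not evident. In this paper we prove the theorem, as an isomorphism of rings, for every odd reducible two-dimensional residual representation over every totally real field, in odd residue characteristic.

Let $p$ be an odd prime and $F$ a totally real field of degree $d$. Let $\Sigma$ be a finite set of finite places containing the set $\Sigma_p$ of places above $p$. Put $G=\Gal(F_\Sigma/F)$, where $F_\Sigma$ is the maximal extension unramified outside $\Sigma$ and infinity. Let $\cO$ be the ring of integers of a finite extension $E/\Q_p$, with uniformizer $\varpi$ and residue field $\F$. Fix a continuous totally odd character $\chi:G\to\cO^\times$. We write $(R,T)$ for the universal pseudo-deformation of $\mathbf 1+\bar\chi$ with determinant $\chi$. Put $m=\dim_\F H^1(G,\F(\bar\chi^{-1}))$. For a non-zero class $x$ in this space, let $R_x$ be the deformation ring, with determinant $\chi$, of the corresponding non-split extension. A prime of $R$ or $R_x$ is \emph{pro-modular} if its pseudo-representation comes from a big Hecke algebra.

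\subsection*{Motivation}

Over $\Q$, Deo \cite{Deo} identified the reduced pseudo-deformation ring with a Hecke algebra when an extension group is one-dimensional and certain local hypotheses hold. Building on Skinner--Wiles \cite{SW} and Pan \cite{Pan}, Zhang obtained the following result in higher degree.

\begin{thm*}[Zhang \cite{Zh1}]
Suppose that $F$ is abelian of even degree, that $p$ splits completely in $F$, and that $\bar\chi$ extends to $G_\Q$. Suppose that $\chi$ is unramified outside $p$, and that it is de Rham with $\bar\chi|_{G_{F_v}}\ne\mathbf 1,\omega^{-1}$ at each $v\mid p$. Suppose also that $\operatorname{Nm}(v)\equiv\chi(\Frob_v)\equiv1\pmod\varpi$ for $v\in\Sigma\setminus\Sigma_p$, and that $d\ge7|\Sigma\setminus\Sigma_p|+4$. Then the components of $\Spec R$ of dimension at least $1+2d$ are pro-modular of dimension $1+2d$. If also $m\le2d-2$, then $R_x$ is a complete intersection of dimension $1+2d$ whose primes are pro-modular.
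\end{thm*}

Zhang later proved a version after base change which includes the exceptional case at $p=3$ \cite{Zh2}. In \cite{Zh3} he removed the degree bound and the tame hypotheses when $\bar\chi|_{G_{F_v}}\neq\omega^{\pm1}$. That result still requires $F$ abelian of even degree, $p$ split and $\bar\chi$ extendable, and it concerns only the reduced union of the large components. Over $\Q$, the same paper determines the dimensions of all components and leaves open whether the ring is reduced. For general $F$, Dotto--Thorne \cite{DT} prove modularity of ordinary residually reducible representations when $\bar\chi|_{G_{F(\zeta_p)}}\ne\mathbf 1$.

\subsection*{Main results and applications}

Let $D$ be any totally definite quaternion algebra over $F$ which is split at the finite places not dividing $p$. If $d$ is even, $D$ may be split at all finite places. Put $\psi=\chi\epsilon$. For a tame level $U^p=\prod_{v\nmid p}U_v$ which is maximal outside $\Sigma$, let $\T_\psi(U^p)$ be the big Hecke algebra of $D^\times$ with central character $\psi$. Let $\m$ be the ideal generated by $\varpi$ and the elements $T_v-1-\chi(\Frob_v)$, $v\notin\Sigma$.

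\begin{mthm}\label{A}
Let $p$, $F$, $\Sigma$ and $\chi$ be arbitrary as above. If $U_v$ is sufficiently small for $v\in\Sigma\setminus\Sigma_p$, then $\m$ is a maximal ideal and the natural map
\[
R\longrightarrow\T_\psi(U^p)_\m
\]
is an isomorphism. The ring $R$ is reduced, $\cO$-flat and Gorenstein. Every irreducible component of $\Spec R$ has dimension $1+2d$.
\end{mthm}

Thus none of the hypotheses in the first part of Zhang's theorem is needed. Moreover, there are no small components and no nilpotents. The proof shows that, up to one fixed twist, Hilbert cusp forms of parallel weight two are Zariski dense in $\Spec R$.

Let $R_x^{\mathrm{rd}}$ be the quotient of $R_x$ parametrizing reducible deformations, and let $\delta_F$ be the Leopoldt defect.

\begin{mcor}\label{B}
Every prime of $R_x$ is pro-modular, and $\dim R_x=\max\{1+2d,\dim R_x^{\mathrm{rd}}\}$. The ring $R_x$ is a complete intersection of dimension $1+2d$ if and only if $\dim R_x^{\mathrm{rd}}\le1+2d$. This holds when $m+\delta_F\le2d$.
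\end{mcor}

Some bound on $m$ is necessary here, because varying the extension class shows that $\dim R_x\ge m-1$. We also obtain a statement stronger than pro-modularity at individual points.

\begin{mcor}\label{C}
Let $\rho:G_F\to\GL_2(\overline\Q_p)$ be continuous, totally odd, unramified almost everywhere and residually reducible. At a suitable tame level, its Hecke eigenspace in the completed cohomology of $D^\times$ is non-zero and has Gelfand--Kirillov dimension $d$.
\end{mcor}

We do not treat $p=2$. For pro-modularity over $\Q$ at that prime, see \cite{OAI}.

\subsection*{The obstructions to the earlier method and the proof strategy}

The argument of \cite{Zh1} finds ordinary modular points on a given component, and this is where abelianity is used. It then applies Pan's patching theorem. That theorem needs the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$, and it needs a prime which is constant at the tame places. The latter requirement causes the degree bound. Our proof uses no ordinary points and has three parts.

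First, we show that $R$ is the degree zero cohomology of a short complex of maximal Cohen--Macaulay modules over a Segre cone. These are modules of covariants of the kind studied by Stanley \cite{Sta}. A variant of Hartshorne's argument \cite{Har} then shows that $\Spec R$ is connected in dimension $2d$, however large $m$ is. It also shows that $R$ is Gorenstein once its dimension is known.

Second, we bound the Gelfand--Kirillov dimension of the closed fibre of completed homology by $d$. The method, which takes symbols of Casimir operators at several radii, is due to Sorgdrager \cite{Sor}. He proves the bound for Banach representations with infinitesimal character, recovers the ideal of \cite{BHHMS}, and proposes an extension to families. We prove the version for families that we need, without claiming priority for it. The relation between Casimir operators and Sen weights is that of Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS}. The use of such bounds for big $R=\T$ theorems goes back to Gee--Newton \cite{GN}. Since our rings need not be regular, we replace their flatness argument by an estimate with symbolic powers.

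Third, we patch at a one-dimensional prime, as in \cite{SW,Pan}. The prime is only required to be irreducible and non-dihedral. We pass between local types at the tame places by level raising \cite{Tay1} and by Taylor's congruences between characters \cite{Tay2}. The argument starts from a modular point unramified outside $p$ and the conductor of $\bar\chi$. We construct it by Serre's device of evaluating a modular form near supersingular points \cite{Ser}; compare \cite{How}. Finally, the theorem of Newton--Thorne \cite{NT} gives generic reducedness.

\subsection*{Organization}
Section~2 concerns modules over Iwasawa algebras. Section~3 studies $R$ and the local conditions at the tame places. Section~4 contains the automorphic arguments and the proofs of the main results.

\subsection{Notations and conventions}\label{conv}
We write $\epsilon$ and $\omega$ for the $p$-adic and mod $p$ cyclotomic characters, $c$ for a complex conjugation, and $q_v=\operatorname{Nm}(v)$. Frobenius elements are geometric and correspond to uniformizers $\varpi_v$. A CNL ring is a complete Noetherian local ring. The dimension of a prime $\p$ of a ring $B$ is $\dim B/\p$, and its residue field is $k(\p)$. For a $B$-module $N$ we put $\Supp N=V(\Ann_BN)$.

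Our assertions may be checked after enlarging $E$. We assume that $E$ contains the conjugates of $F$ and the finitely many roots of unity used below. The quotient of $\psi$ by the Teichm\"uller lift of $\bar\psi$ has a square root with values in $1+\varpi\cO$. Twisting by this square root identifies pseudo-deformation rings. For small tame level it also identifies spaces of automorphic forms and Hecke algebras. \emph{We therefore assume that $\psi$ has finite order prime to $p$.} Let $\Sigma_0$ be the union of $\Sigma_p$ and the places where $\bar\chi$ ramifies. Then $\chi$ is unramified outside $\Sigma_0$.

\section{Modules over Iwasawa algebras}

\subsection{Dimension theory}\label{iw}
For each $v\mid p$, let $D_v$ be a quaternion algebra over $F_v$, possibly split. It has a basis $1,\mathbf i,\mathbf j,\mathbf k=\mathbf{ij}=-\mathbf{ji}$ with $\mathbf i^2=u_v\in\cO_{F_v}^\times$ and $\mathbf j^2=\varpi_v$. Let $e_v$ and $f_v$ be the ramification index and residue degree. Choose Teichm\"uller lifts $t_1,\dots,t_{f_v}$ of an $\F_p$-basis of the residue field. Let $\{a_{i,l}\}$ be the $\Q_p$-basis of $F_v$ which is dual, under the trace, to $\{\varpi_v^it_l:0\le i<e_v,\ 1\le l\le f_v\}$.

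For $\kappa$ large, the $3d$ elements $\exp(p^\kappa a_{i,l}X)$, with $v\mid p$ and $X\in\{\mathbf i,\mathbf j,\mathbf k\}$, form an ordered basis of a uniform pro-$p$ group $H$ with $[H,H]\subset H^{p^2}$. This group is open in the norm one subgroup of $\prod_{v\mid p}D_v^\times$. Put
\[
\Lambda=\cO[[H]],\qquad b_{X,i,l}=[\exp(p^\kappa a_{i,l}X)]-1.
\]
The graded ring of $\Lambda$ for the $\m_\Lambda$-adic filtration is a commutative polynomial ring in $3d+1$ variables.

We use the following standard facts; see \cite{Ven} and \cite[Appendix A]{GN}. For a finitely generated $\Lambda$-module $N$, the length of $N/\m_\Lambda^kN$ is eventually a polynomial in $k$. Write $\dim_\Lambda N$ for its degree. Modules with $\dim_\Lambda\le j$ form a Serre subcategory, on which the multiplicity in degree $j$ is additive. A non-zero module has projective dimension at least $3d+1-\dim_\Lambda N$. If equality holds, all its non-zero submodules have the same dimension. When $\dim_\Lambda N\le d$, we write $e(N)\in\Z_{\ge0}$ for the multiplicity in degree $d$.

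\begin{lem}\label{filt}
Let $B$ be a CNL domain and $\fr$ a one-dimensional prime. Then $B/\m_B^k$ has a filtration with $O(k^{\dim B-1})$ graded pieces, each of which is a quotient of $B/\fr$.
\end{lem}

\begin{proof}
The symbolic powers $\fr^{(k)}$ have intersection zero, so they tend to zero by Chevalley's lemma. Also $\fr^{(k)}\cap\m_B^j\subset\fr^k$ for large $j$, by primary decomposition. Hence the symbolic and $\fr$-adic topologies agree. Swanson's theorem \cite{Swa} says that in this case there is an $h$ with $\fr^{(hk)}\subset\fr^k$ for all $k$.

Contract a composition series of $B_\fr/\fr^{hk}B_\fr$ to $B/\fr^{(hk)}$. This gives $O(k^{\dim B-1})$ graded pieces, each a fractional ideal of $B/\fr$. Ideals of a one-dimensional local domain need a bounded number of generators. We may therefore refine the filtration into cyclic pieces and take its image in $B/\m_B^k$.
\end{proof}

\begin{prop}\label{support}
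Let $N\ne0$ be a finitely generated torsion-free $\Lambda$-module. Let $B$ be a CNL $\cO$-algebra with finite residue field, acting faithfully and $\Lambda$-linearly on $N$. Suppose that $\dim_\Lambda N/\m_BN\le d$.

1) Every irreducible component of $\Spec B$ has dimension at least $1+2d$.

2) If $\dim B=1+2d$, then $\dim_\Lambda N/\q N=d+1$ and $N\otimes_Bk(\q)\ne0$ for every one-dimensional prime $\q$.

3) If $\dim B=1+2d$ and $N$ is $\Lambda$-free, every system of parameters of $B$ is $N$-regular.
\end{prop}

\begin{proof}
Choose $a$ with $\m_B^aN\subset\m_\Lambda N$. Then $\m_B^{ak}$ kills $N/\m_\Lambda^kN$. For a proper ideal $J$, a composition series of $B/(J+\m_B^{ak})$ gives
\begin{equation}\label{triv}
\dim_\Lambda N/JN\le\dim B/J+d.
\end{equation}
Let $\p$ be a minimal prime, and choose $g\ne0$ with $g\p=0$. The module $gN$ is a non-zero torsion-free quotient of $N/\p N$. Hence $\dim_\Lambda N/\p N=3d+1$, and 1) follows.

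For 2), take $\p\subset\q$. Lemma \ref{filt} for $B/\p$ gives
\[
3d+1=\dim_\Lambda N/\p N\le2d+\dim_\Lambda N/\q N.
\]
With \eqref{triv}, this determines $\dim_\Lambda N/\q N$. If $N\otimes k(\q)$ vanished, one element outside $\q$ would kill $N/\q N$, contrary to \eqref{triv}.

For 3), let $N_i\neq0$ be the quotient of $N$ by the first $i$ parameters. By \eqref{triv}, $\dim_\Lambda N_i\le3d+1-i$. Suppose that $N_i$ has projective dimension at most $i$. Then all its non-zero submodules have dimension $3d+1-i$. The kernel and cokernel of the next parameter on $N_i$ have the same multiplicity in this degree, namely zero. So the kernel vanishes, and $N_{i+1}$ has projective dimension at most $i+1$.
\end{proof}

\subsection{Casimir operators in families}
An embedding $\sigma:F\to E$ determines a place $v\mid p$ and a simple factor of $\operatorname{Lie}(H)\otimes E$. Write $X_\sigma$ for the component of $X$ in this factor. The element
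\[
\Omega_\sigma=\sigma(\varpi_v)\mathbf i_\sigma^2+\sigma(u_v)\mathbf j_\sigma^2-\mathbf k_\sigma^2
\]
of the enveloping algebra is a non-zero multiple of the Casimir operator of that factor. We view it in the locally analytic distribution algebra $D(H,E)$, where
\begin{equation}\label{log}
p^\kappa X_\sigma=\sum_{i,l}\sigma(\varpi_v^it_l)\log(1+b_{X,i,l}).
\end{equation}

Let $A=\cO[[x_1,\dots,x_g]]$ act $\Lambda$-linearly on $M=\Lambda^r$, with basis $\mathbf e_1,\dots,\mathbf e_r$. We have $\m_A^aM\subset\m_\Lambda M$ for some $a$. So if $\theta\in E[[x]]$ converges on the open unit polydisc, the series $\theta(x)\mathbf e_j$ converges in $D(H,E)^r$.

\begin{thm}\label{casimir}
Suppose that for every $\sigma$ there is such a series $\theta_\sigma$ with $\Omega_\sigma\mathbf e_j=\theta_\sigma(x)\mathbf e_j$ for all $j$. Then $\dim_\Lambda M/\m_AM\le d$.
\end{thm}

\begin{proof}
Attach to $b_{X,i,l}$ the number $\eta=i/e_v$ if $X=\mathbf j,\mathbf k$, and $\eta=(i+\frac12)/e_v$ if $X=\mathbf i$. Give this variable the weight $p^{-\eta}\in(1/p,1]$. Let $w(\beta)$ be the weight of the ordered monomial $b^\beta$. For $N\ge1$ and $0<s<1/2$, define on $A[[H]]$
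\[
\nu\Big(\sum c_{\alpha\beta}x^\alpha b^\beta\Big)=\min\big\{v_p(c_{\alpha\beta})+|\alpha|/N+s\,w(\beta)\big\}.
\]
Since $[H,H]\subset H^{p^2}$, the commutator of two $b$'s is a convergent sum of words of value at least $\min(1,ps)>2s$. Reordering a word therefore changes it only by terms of larger value. Thus $\nu$ is multiplicative, and its graded ring is the commutative polynomial ring over $\F$ in the symbols of $\varpi$, $x$ and $b$. We also use $\nu$ on free modules, modulo $\varpi$, and after inverting $p$ and completing.

Write $M=A[[H]]^r/L$, and let $\bar L$ be the image of $L$ modulo $\varpi$. As $M$ is $\cO$-flat, $L\cap\varpi A[[H]]^r=\varpi L$.

\emph{Step} I. \emph{There is an $N$ such that, for all small $s$, each $\bar\ell\in\bar L$ has a lift $\ell\in L$ with $\nu(\ell)=\nu(\bar\ell)$.}

Order the monomials $x^\alpha b^\beta\mathbf e_j$ by $|\alpha|$, then by $w(\beta)$, then by a fixed monomial order. The initial monomial of a series is its smallest one. By Dickson's lemma, there are finitely many $\ell_i\in L$ such that the initial monomial of every non-zero element of $\bar L$ is divisible by that of some $\bar\ell_i$. Choose $N$ so that these finitely many monomials satisfy $|\alpha|/N<v_p(\varpi)$.

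For small $s$ we then have $\nu(\ell_i)=\nu(\bar\ell_i)$. Moreover, the initial monomials of the $\bar\ell_i$ do not change if we order first by $\nu$ and then by the previous order. Division with respect to this second order converges. It gives $\bar\ell=\sum\bar a_i\bar\ell_i+\bar\ell'$, where $\nu(\bar a_i\bar\ell_i)\ge\nu(\bar\ell)$ and no monomial of $\bar\ell'$ is divisible by the initial monomial of an $\bar\ell_i$. Since $\bar\ell'\in\bar L$, the first order shows that $\bar\ell'=0$. Lifting the $\bar a_i$ coefficientwise proves the claim. We fix this $N$.

\emph{Step} II. \emph{Let $s$ be small. Suppose that an element of $L[1/p]$ has symbol $\varpi^aQ(b)\mathbf e_j$, with $Q\in\F[b]$. Then $Q\mathbf e_j=0$ in the graded module of $M/\m_AM$ for the weight filtration.}

After scaling, the element $\ell$ lies in $L$. If $a>0$, then $\nu(\bar\ell)>\nu(\ell)$. Subtracting the lift of $\bar\ell$ from Step I preserves the symbol and gives an element of $\varpi L$. Dividing by $\varpi$ lowers $a$. Once $a=0$, reduce modulo $\m_A$.

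\emph{Step} III. We compute the symbols of $\Omega_\sigma$. Put $g_s(\mu)=sp^\mu-\mu$. Consider \eqref{log} for $\mathbf j$ and $\mathbf k$, and formally multiply the series for $\mathbf i$ by $\sigma(\varpi_v)^{1/2}$. In each series, the term in $b^{p^n}$ has value $g_s(n-\eta)$, where $\eta$ is attached to $b$. A term in $b^k$, with $k$ not a power of $p$, has larger value than the term in $b^{p^{v_p(k)}}$.

Fix $\eta\in\frac1{2e_v}\Z\cap[0,1)$. Let $n$ be a large multiple of $f_v$, and take $s=p^{\eta-n}/\log p$. The strictly convex function $g_s$ has its unique minimum at $n-\eta$. Put $y_{X,i,\sigma}=\sum_l\overline{\sigma(t_l)}\,b_{X,i,l}$. Up to a non-zero scalar and a power of $\varpi$, the symbol of $\Omega_\sigma$ is the $p^n$-th power of
\begin{equation}\label{symbols}
y_{\mathbf i,i,\sigma}^2\quad\text{if }\eta=\tfrac{i+1/2}{e_v},\qquad\qquad
\overline{\sigma(u_v)}\,y_{\mathbf j,i,\sigma}^2-y_{\mathbf k,i,\sigma}^2\quad\text{if }\eta=\tfrac i{e_v}.
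\end{equation}
Moreover, $\nu(\Omega_\sigma)=-2n+O(1)$. On the other hand, $\nu(\theta_\sigma)$ is finite and independent of $s$, because $N$ is fixed. Take $n$ so large that $\nu(\Omega_\sigma)<\min\{0,\nu(\theta_\sigma)\}$.

Choose truncations $\Omega'$ of $\Omega_\sigma$ and $\theta'$ of $\theta_\sigma$ such that $\nu(\Omega_\sigma-\Omega')\ge0$ and such that the image $\mathbf m$ of $(\Omega'-\theta')\mathbf e_j$ in $M[1/p]=\Lambda[1/p]^r$ has $\nu(\mathbf m)\ge0$. This is possible by the hypothesis. Then $(\Omega'-\theta')\mathbf e_j-\mathbf m$ lies in $L[1/p]$ and has the same symbol as $\Omega_\sigma\mathbf e_j$. By Step II, a power of each polynomial in \eqref{symbols} kills the graded module of $M/\m_AM$. This graded module does not depend on $s$.

As $\sigma$ runs over $f_v$ embeddings with distinct reductions, the $y_{X,i,\sigma}$ form a basis of the span of the $b_{X,i,l}$. The polynomials \eqref{symbols} therefore cut out a product of $d$ curves. So the weight filtration on $M/\m_AM$ has growth $O(k^d)$. A monomial of weight at least $k$ lies in $\m_\Lambda^k$, and the theorem follows.
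\end{proof}

\section{Galois deformation theory}

\subsection{The universal pseudo-deformation ring}
Put $a_\pm(g)=\frac12(T(g)\pm T(cg))$ and $y(g,h)=a_+(gh)-a_+(g)a_+(h)$. The reducible locus of $\Spec R$ is defined by $y=0$. Wherever $y_0=y(g_0,h_0)$ is invertible, the formula
\begin{equation}\label{wiles}
g\longmapsto\begin{pmatrix}a_+(g)&y(g,h_0)/y_0\\y(g_0,g)&a_-(g)\end{pmatrix}
\end{equation}
defines a representation with trace $T$ and absolutely irreducible fibres; see \cite[\S2.1]{Pan}. We write $\rho(\p)$ for the semisimple representation at a prime $\p$.

The Cayley--Hamilton quotient of $R[[G]]$ is a generalized matrix algebra $\left(\begin{smallmatrix}R&B_+\\B_-&R\end{smallmatrix}\right)$, where $B_\pm$ are finite $R$-modules. Put
\[
S=\operatorname{Sym}_R(B_+\oplus B_-)/(b_+\otimes b_--b_+b_-),
\]
graded with $B_\pm$ in degree $\pm1$. Then $S_0=R$. The ring $S$ carries the universal representation with trace $T$ and $\rho(c)=\operatorname{diag}(1,-1)$; see \cite[\S\S1.3--1.4]{BC} and \cite{WE}. In particular, its completion at the homogeneous maximal ideal represents the lifts of $\mathbf 1\oplus\bar\chi$ with determinant $\chi$ and this value at $c$.

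\begin{thm}\label{structure}
1) Every irreducible component of $\Spec R$ has dimension at least $1+2d$.

2) If $\Spec R=Z_1\cup Z_2$, where the $Z_i$ are non-empty unions of irreducible components, then $\dim(Z_1\cap Z_2)\ge2d$.

3) If $\dim R=1+2d$, then $R$ is Gorenstein.
\end{thm}

\begin{proof}
Let $a,m,n$ be the dimensions of $H^1(G,-)$ for $\mathbf 1,\bar\chi^{-1},\bar\chi$. By the global Euler characteristic formula, the corresponding groups $H^2$ have dimensions $a-1$, $m-d$, $n-d$. Grade $\cO[t_1,\dots,t_a,X_1,\dots,X_m,Y_1,\dots,Y_n]$ by giving $t,X,Y$ the degrees $0,1,-1$. Let $Q_0$ be the completion of its degree zero part at the origin of the special fibre. Let $Q=\bigoplus Q_k$ be the base change of the whole ring to $Q_0$, with homogeneous maximal ideal $\mathfrak n$. Then $\dim Q_0=N:=a+m+n$.

The tangent space of the lifting problem is $H^1(G,\ad(\mathbf 1\oplus\bar\chi))$. Hence there is a graded surjection $Q\to S$ which is bijective on tangent spaces. Let $I$ be its kernel. Lift the universal representation to a continuous map $G\to\GL_2(Q/\mathfrak nI)$ with determinant $\chi$ and with entries homogeneous of the same degrees as before. A linear form on $(I/\mathfrak nI)_k$ sends the obstruction cocycle to a class in $H^2(G,\bar\chi^{-k})$ if $|k|\le1$, and to zero otherwise. By Mazur's argument \cite[\S1.6]{Maz}, a non-zero form gives a non-zero class. (As $p$ is odd, any lift can be conjugated to take the prescribed value at $c$.) Allowing zero generators, $I$ is thus generated by $a-1$, $m-d$ and $n-d$ elements of degrees $0$, $1$ and $-1$.

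Let $K$ be the degree zero part of the Koszul complex on these generators. It lies in cohomological degrees $[-(N-1-2d),0]$. We have $H^0(K)=R$, and all its cohomology is supported on $\Spec R$. Its terms are sums of modules $Q_k$ with $d-m\le k\le n-d$.

We claim that $Q_k$ is a maximal Cohen--Macaulay $Q_0$-module for $-m<k<n$. The radical of $\m_{Q_0}Q$ is $(\varpi,t,X)\cap(\varpi,t,Y)$. The local cohomology of $Q$ at the first ideal lies in degrees $\le-m$, and that at the second lies in degrees $\ge n$. So Mayer--Vietoris gives
\begin{equation}\label{MV}
H^i_{\m_{Q_0}}(Q_k)\simeq H^{i+1}_{\mathfrak n}(Q)_k\qquad(-m<k<n).
\end{equation}
The right side vanishes unless $i=N$, which proves the claim. Consequently, for $\p\in\Spec R$,
\begin{equation}\label{depth}
H^i_\p(K_\p)=0\qquad\text{for }i<1+2d-\dim R/\p.
\end{equation}

If $\p$ is minimal, then $H^0_\p(K_\p)=R_\p\ne0$. This proves 1).

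For 2), we may suppose that $Z_1$ and $Z_2$ share no component. Let $\p$ be a generic point of $Z_1\cap Z_2$, and let $U$ be the punctured spectrum of $(Q_0)_\p$. If $\dim R/\p<2d$, then \eqref{depth} gives $R_\p\simeq H^0(U,K)$. But $K|_U$ is supported on the disjoint non-empty closed sets $Z_i\cap U$. So $H^0(U,K)$ splits into two summands, and $1$ has non-zero image in both. This is impossible, since $R_\p$ is indecomposable.

For 3), suppose that the lowest non-zero $H^i(K)$ has $i<0$. At a generic point of its support, this contradicts \eqref{depth}. Thus $K$ resolves $R$, and \eqref{depth} shows that $R$ is Cohen--Macaulay. Further, \eqref{MV} identifies $H^N_{\m_{Q_0}}(Q_k)$ with the Matlis dual of $Q_{n-m-k}$, compatibly with multiplication. The degrees of our generators sum to $m-n$. By local duality and the self-duality of Koszul complexes, the canonical dual of $K$ is a shift of $K$. Hence $R$ is its own canonical module.
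\end{proof}

\subsection{Good primes}

\begin{defn}
A prime $\q$ of $R$ is \emph{good} if it is one-dimensional and $\rho(\q)$ is irreducible and not dihedral. Here dihedral means induced from a quadratic extension, after extension of scalars.
\end{defn}

\begin{prop}\label{good}
The locus of reducible or dihedral primes is closed of dimension at most $1+d$. If $Z_1,Z_2$ are as in Theorem \ref{structure} and share no component, then $Z_1\cap Z_2$ contains a good prime.
\end{prop}

\begin{proof}
The reducible locus is the finite image of $\Spec\cO[[G^{\mathrm{ab},p}]]$, and $G^{\mathrm{ab},p}$ has rank at most $d$. If $\rho(\p)$ is induced from $L$, reduction shows that $\bar\chi$ is the quadratic character of $L/F$. Then $L$ is a CM field. Let $\Gamma^-$ be the minus part of the maximal abelian pro-$p$ quotient of $\Gal(F_\Sigma/L)$; it has rank $d$. Induce the product of $(\chi|_{G_L})^{1/2}$ with the universal character of $\Gamma^-$. This gives a map $R\to\cO[[\Gamma^-]]$, which is finite because each $\gamma+\gamma^{-1}$ lies in its image. The dihedral locus is the image of the map on spectra. This proves the first assertion.

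One-dimensional primes are dense in every closed subset of positive dimension. For $d\ge2$, the second assertion therefore follows from $2d>1+d$.

Let $d=1$. If the assertion fails, $Z_1\cap Z_2$ contains a two-dimensional component of the locus just described. Twist so that $\chi$ has finite order. That component contains a characteristic zero point $\p$ such that $\rho(\p)$ has finite image and splits over an abelian extension of $\Q$ or of an imaginary quadratic field. Leopoldt's conjecture holds for such fields \cite{Bru}, so $H^2(G,\ad\rho(\p))=0$. Hence $\Spec S$ is regular along the closed $\mathbb G_m$-orbit over $\p$, which corresponds to $\rho(\p)$. Every component of $\Spec R$ through $\p$ is the image of a component of $\Spec S$ containing this orbit. So $\p$ lies on only one component, a contradiction.
\end{proof}

\begin{lem}\label{TW}
Let $\q$ be good, and put $\rho=\rho(\q)$ and $N=\ker(\epsilon:G\to\Z_p^\times)$.

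1) The image of $\rho(N)$ in $\operatorname{PGL}_2$ is Zariski dense.

2) Let $r=\dim H^1(G,\ad\rho(1))$. There are $\sigma_1,\dots,\sigma_r\in N$ such that each $\rho(\sigma_i)$ has distinct eigenvalues and the map $\phi\mapsto(\tr\phi(\sigma_i)\rho(\sigma_i))_i$ is an isomorphism $H^1(G,\ad\rho(1))\to k(\q)^r$.
\end{lem}

\begin{proof}
The projective image of $G$ lies neither in a Borel subgroup nor in the normalizer of a torus. So it is finite or Zariski dense. It is an extension of a cyclic group by a pro-$p$ group. A finite subgroup of $\operatorname{PGL}_2$ of this form fixes a line or normalizes a torus. The image of $G$ is therefore dense, and so is that of its commutator subgroup. This proves 1).

For 2), suppose that $\tr\phi(\sigma)\rho(\sigma)=0$ whenever $\sigma\in N$ has distinct eigenvalues. Consider the Zariski closure of $(\phi,\rho)(N)$ in $\mathfrak{sl}_2\rtimes\GL_2$. Each of its components maps onto $\operatorname{PGL}_2$, so the equality holds for all $\sigma\in N$. Thus $\phi|_N$ defines a first order deformation of the absolutely irreducible $\rho|_N$ with constant trace. Such a deformation is trivial. Since $(\ad\rho)^N=0$, inflation-restriction gives $\phi=0$. The linear forms in question therefore span the dual space.
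\end{proof}

\subsection{Local conditions away from $p$}\label{types}
Let $\Gamma_0$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F(\bar\chi,\zeta_p)$ unramified outside $\Sigma$. Then $T$ and $\epsilon$ factor through $\Gamma_0$. For $v\in\Sigma\setminus\Sigma_p$, fix a Frobenius lift $\varphi_v$ corresponding to $\varpi_v$. Fix $\tau_v\in I_v$ generating both $\bar\chi(I_v)$ and the $\Z_p$-quotient of $I_v$. These two elements generate the image of $G_{F_v}$ in $\Gamma_0$, and this remains true when $\Sigma$ is enlarged. We write $q=q_v$.

A \emph{type} at $v$ is one of the following symbols. To each we attach an affine $\cO$-scheme $Y$ of pairs of matrices $(\Phi,\Xi)$, which stand for the images of $(\varphi_v,\tau_v)$. The characters $\xi$ have $p$-power order and are viewed as characters of $I_v$ by class field theory.

\begin{itemize}
\item $\nr$, for $v\notin\Sigma_0$. Here $\Xi=1$ and $\det\Phi=\chi(\varphi_v)$.

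\item $\St(\gamma)$, for $v\notin\Sigma_0$ and $\gamma^2=\psi(\varphi_v)$. The $2\times4$ matrix $(\Xi-1\mid\Phi-q\gamma)$ has rank at most one, $\tr\Xi=2$ and $\tr\Phi=(1+q)\gamma$.

\item $\SC(\xi)$, for $v\notin\Sigma_0$ and $\xi\ne1$ a character of $\F_{q^2}^\times/\F_q^\times$. Here $\tr\Xi=\xi(\tau_v)+\xi(\tau_v)^{-1}$, $\det\Xi=1$, $\tr\Phi=\tr\Phi\Xi=0$ and $\det\Phi=\chi(\varphi_v)$.

\item $\PS(\xi)$, for $\xi$ a character of $\F_q^\times$, non-trivial if $v\notin\Sigma_0$. Put $\zeta_1=\xi(\tau_v)$ and $\zeta_2=\chi(\tau_v)/\zeta_1$, so that $\zeta_1\ne\zeta_2$. This scheme has an extra coordinate $\alpha\in\mathbb G_m$, and we put $\beta=\chi(\varphi_v)/\alpha$. The $2\times2\times2$ tensor $(\Xi-\zeta_2,\Phi-\beta)$ lies on the cone over the Segre variety $(\mathbb P^1)^3$, $\tr\Xi=\zeta_1+\zeta_2$ and $\tr\Phi=\alpha+\beta$.
\end{itemize}

For $v\notin\Sigma_0$ we keep only one character from each pair $\{\xi,\xi^{-1}\}$. On the last scheme, $\alpha$ is an eigenvalue of $\Phi$ and
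\begin{equation}\label{alpha}
(\zeta_1-\zeta_2)\alpha=\tr\Xi\Phi-\zeta_2\tr\Phi.
\end{equation}
A prime $\p$ with $\rho(\p)$ irreducible \emph{satisfies} a type if its pair of matrices gives a point of $Y$, for some $\alpha$ in the last case. By \eqref{wiles}, this is a closed condition on the irreducible locus. In characteristic zero, a prime which is ramified at $v$ satisfies at most one type there.

\begin{lem}\label{local}
1) Every irreducible prime $\p$ satisfies some type at $v$.

2) Each $Y$ is $\cO$-flat. Its generic fibre is smooth, its special fibre is reduced, and both have pure dimension $3$.
\end{lem}

\begin{proof}
1) Let $v\in\Sigma_0$. The prime-to-$p$ part of $\tau_v$ is central in the image of $G_{F_v}$ and has distinct eigenvalues. So $\rho(\p)|_{G_{F_v}}$ is a sum of characters and has type $\PS(\xi)$. If $v\notin\Sigma_0$, then $\Phi^{-1}\Xi\Phi=\Xi^q$. The eigenvalues $\zeta^{\pm1}$ of $\Xi$ thus have $p$-power order, and $\zeta^q=\zeta^{\pm1}$. For $\zeta\ne1$ we obtain $\PS$ or $\SC$, according to the sign. For $\zeta=1$ we obtain $\nr$ or $\St$.

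2) The scheme for $\nr$ is smooth. The scheme for $\SC$ is, \'etale locally over the smooth surface of matrices $\Phi$, given by $xy=\lambda$ with $0\ne\lambda\in\cO$.

The other two are cut out by two equations in a flat Cohen--Macaulay scheme of relative dimension $5$. It is therefore enough to show that their fibres are smooth of dimension $3$ outside a subset of the special fibre of dimension at most $2$. For $\St$, the complement of the zero matrix is an affine bundle over $\mathbb P^1$ of relative dimension $2$, and it contains the generic fibre. For $\PS$, the locus where $\zeta_1-\zeta_2$ or $\alpha-\beta$ is invertible is parametrized by $\alpha$ and a rank one idempotent. Suppose that $\zeta_1=\zeta_2$ on the special fibre. There the locus $\Xi\ne\zeta_2$ is parametrized by a non-zero nilpotent matrix, a scalar and a square root $\alpha$ of $\chi(\varphi_v)$. What remains has $\Xi=\zeta_2$, $\alpha=\beta$ and $\Phi-\beta$ nilpotent, and so has dimension $2$.
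\end{proof}

\section{Pro-modularity}

\subsection{Hecke algebras and completed homology}
A \emph{level datum} is a triple $(D,U,\xi)$ of the following kind. The quaternion algebra $D$ is totally definite and is split at the finite places outside $\Sigma$. For each finite $v\nmid p$, the open subgroup $U_v\subset D_v^\times$ contains the centre and is compact modulo it. The finite order character $\xi_v:U_v\to\cO^\times$ extends $\psi_v$. For $v\notin\Sigma$, we require that $U_v=F_v^\times\GL_2(\cO_{F_v})$ and that $\xi_v$ be trivial on $\GL_2(\cO_{F_v})$.

Consider the locally constant functions $D^\times\backslash(D\otimes_F\A_F^\infty)^\times\to E/\cO$ which have central character $\psi$ and transform by $\xi_v$ under right translation by $U_v$. Let $M=M(D,U,\xi)$ be the Pontryagin dual of the localization of this space at $\m$. The localized big Hecke algebra is topologically generated by the $T_v$, $v\notin\Sigma$, and acts faithfully on $M$. It is a quotient of $R$ via $T(\Frob_v)\mapsto T_v$; see \cite[\S3.3]{Pan}. We freely use the Jacquet--Langlands correspondence and local-global compatibility for Hilbert modular forms.

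Choose $H$ as in \S\ref{iw}. The stabilizers in $D^\times/F^\times$ at level $UH$ are finite and embed in $H$, so they are trivial. Thus $M$ is finite free over $\Lambda$.

\begin{prop}\label{GK}
We have $\dim_\Lambda M/\m_RM\le d$.
\end{prop}

\begin{proof}
Choose a surjection $A=\cO[[x]]\to R$. For each $\sigma$, the square of the difference of the $\sigma$-Sen weights is an analytic function on the rigid generic fibre of $R$. See \cite{PQ}, or apply \cite{Sen} to the representation over $S$ and take the degree zero part. This function lifts to the open polydisc.

Let $W$ be the tensor product of $\bigotimes_\sigma\operatorname{Sym}^{2k_\sigma}$ with a finite-dimensional smooth representation of $H$, over a finite extension of $E$. Then $\Omega_\sigma$ acts on $W$ as $c_\sigma((2k_\sigma+1)^2-1)$, with $c_\sigma$ independent of $W$. After extending scalars, $\Hom_\Lambda(M,W)$ has a basis of classical eigenforms, whose $\sigma$-Hodge--Tate weights differ by $2k_\sigma+1$. Hence there is a convergent series $\theta_\sigma$ such that $\Omega_\sigma\mathbf e_j-\theta_\sigma(x)\mathbf e_j$ is killed by every $\Lambda$-linear map $M\to W$, for every $W$. The matrix coefficients of these $W$ span the locally polynomial functions on $H$, viewed in the adjoint group. These are dense in the locally analytic functions. So the difference is zero, and Theorem \ref{casimir} applies.
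\end{proof}

\begin{defn}
A \emph{modular point} is a prime of $R$ attached to a non-CM cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$ of parallel weight two which is supercuspidal at all $v\mid p$. An irreducible component is \emph{modular} if it contains a modular point.
\end{defn}

Whether such a $\pi$ occurs in $M$ depends only on the $\pi_v$ for $v\in\Sigma\setminus\Sigma_p$. In particular, it does not depend on the ramification of $D$ above $p$.

\begin{prop}\label{modular}
1) A modular point is a regular point of $\Spec R$. The component through it has dimension $1+2d$.

2) $\Supp M$ is the union of the components which contain a modular point occurring in $M$. These points are dense in $\Supp M$.

3) For a one-dimensional $\q\in\Supp M$, we have $\dim_\Lambda M/\q M=d+1$ and $M\otimes_Rk(\q)\ne0$.
\end{prop}

\begin{proof}
The tangent space at a modular point is $H^1(G,\ad\rho_\pi)$. Newton--Thorne \cite{NT} prove that $H^1_f(F,\ad\rho_\pi)=0$ for every non-CM regular algebraic cuspidal $\pi$. So the tangent space injects into $\bigoplus_{v\in\Sigma}H^1(F_v,\ad\rho_\pi)/H^1_f$. Each $\pi_v$ is generic, so $H^2(F_v,\ad\rho_\pi)=0$, and this sum has dimension $2d$. Now 1) follows from Theorem \ref{structure}(1).

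For 2), we use an idea of Emerton--Pa\v sk\=unas \cite{EP}. For $v\mid p$, choose a maximal order of $D_v$ and a traceless element $\beta_v$ in it whose square is a non-square unit. Let $H_n$ be the group of norm one elements which are congruent to $1$ modulo $\varpi_v^n$ at each $v\mid p$. Define a character $\vartheta_n$ of $H_n$ of order $p$ as follows: on the factor at $v$, send $1+\varpi_v^nX$ to the value at $\operatorname{trd}(\beta_vX)$ of a non-trivial additive character of the residue field. An automorphic representation with central character $\psi$ which contains $\vartheta_n$ has supercuspidal transfer at every $v\mid p$. Indeed, its local component contains an unramified simple stratum if $D_v$ is split \cite[\S14.5]{BH}, and is not a character otherwise.

For $n$ large, the $(H_n,\vartheta_n^{-1})$-coinvariants of $M$ are $\cO$-free and reduce to $(M/\varpi)_{H_n}$. So $M$ embeds in the product of these coinvariants. Hence the points supercuspidal above $p$ are dense in $\Supp M$. By Propositions \ref{GK} and \ref{support}, each component of $\Supp M$ has dimension at least $1+2d$. By Proposition \ref{good}, we may discard the CM points. Now 1) gives 2), and Proposition \ref{support}(2) gives 3).
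\end{proof}

The proof also shows that identities between Hecke correspondences on $M$ may be checked on cuspidal automorphic representations.

We attach a local datum to each type. The subgroups below are understood to be multiplied by the centre.
\begin{itemize}
\item For $\nr$, take $\GL_2(\cO_{F_v})$.
\item For $\St(\gamma)$, take $D_v$ ramified, $U_v=D_v^\times$ and the character $\gamma^{\operatorname{val}\circ\operatorname{Nrd}}$.
\item For $\SC(\xi)$, take $D_v$ ramified, $\cO_{D_v}^\times$ and $\xi$.
\item For $\PS(\xi)$, take $U_0(v^j)$ with $j=\max\{1,\operatorname{cond}\psi_v\}$, and the character $(a_{il})\mapsto\psi_v(a_{22})\xi(a_{11}/a_{22})$.
\end{itemize}
For a system $\ty=(\ty_v)_{v\in\Sigma\setminus\Sigma_p}$ we obtain a module $M(\ty)$. Here $D$ is also ramified at one place above $p$ if parity requires it. Each modular point occurs in exactly one $M(\ty)$, and it satisfies the types $\ty_v$. By density, so does every irreducible prime in $\Supp M(\ty)$.

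For $v\notin\Sigma_0$, the data $\PS(1)$ and $\SC(1)$ also make sense. The types occurring in the first are $\nr$ and $\St(\pm\gamma)$. Those occurring in the second are $\St(\pm\gamma)$.

\subsection{The first modular point}

\begin{prop}\label{seed}
There is a modular point which is unramified outside $\Sigma_0$.
\end{prop}

\begin{proof}
Take $\Sigma=\Sigma_0$. By Proposition \ref{modular}, it suffices to find a level datum with $M\ne0$.

Let $E_0/\F_{p^2}$ be a supersingular elliptic curve all of whose endomorphisms are rational. Put $D=\operatorname{End}(E_0)\otimes F$ and $K=(\operatorname{End}(E_0)\otimes\cO_F\otimes\Z_p)^\times$. Then $D$ is totally definite and split at the finite places away from $p$. Let $\mathcal A/\mathcal W$ be the universal deformation of $E_0\otimes\cO_F$ with its $\cO_F$-action. The Lie algebra of $E_0\otimes\cO_F$ is free over $\cO_F\otimes\F_{p^2}$. So, even if $p$ ramifies in $F$, polarizations lift and $\mathcal W$ is a completed local ring of a Hilbert modular scheme \cite[\S1]{Rap}. By Serre--Tate theory, $K$ acts on $(\mathcal W,\mathcal A[p^\infty])$, and $D^\times\cap K$ acts by prime-to-$p$ quasi-isogenies.

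Let $\mathbf E$ be the holomorphic Eisenstein series of parallel weight $p$ attached to $\mathbf 1$ and the Teichm\"uller lift of $\bar\chi$ \cite[\S3]{Shi}. It exists because $p\ge3$ is odd and $\bar\chi$ is totally odd. It is defined over a number field, and its level is supported in $\Sigma_0$. Since $q_v^{p-1}\equiv1\pmod p$, its eigenvalues reduce to those of $\mathbf 1\oplus\bar\chi$.

Choose $n$ such that $p^n$ is divisible by the $p$-part of the level. Let $\Spec\mathcal W_n$ be the closure in $\mathcal A[p^n]^2$ of the scheme of $\cO_F/p^n$-bases over $\mathcal W[1/p]$. Put $\mathcal L=(\det\omega_{\mathcal A})^{\otimes p}\otimes\mathcal W_n$. This is a finite $\mathcal W$-module with a semilinear $K$-action. Extend scalars, with completion, to a complete discrete valuation ring which has residue field $\overline\F_p$ and over whose fraction field $\mathbf E$ is defined.

Evaluate $\mathbf E$ on $\mathcal A$, with the tautological basis and with all translates of a prime-to-$p$ level structure. We obtain a Hecke eigenfunction
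\[
f:\GL_2(\A_F^{p,\infty})\longrightarrow\mathcal L[1/p].
\]
It is left equivariant under $D^\times\cap K$ and right invariant under the tame level. It is non-zero, because $\Spec\mathcal W_n[1/p]$ is flat over the Hilbert modular variety and its translates meet every geometric component.

There are only finitely many double cosets, so after scaling $f$ takes values in $\mathcal L$. Take its first non-zero term for the filtration by powers of the maximal ideal. This is an eigenfunction with values in a finite-dimensional $\overline\F_p$-space. The group $K$ acts on that space through a finite quotient, since the modules $\mathcal L/\m_{\mathcal W}^j\mathcal L$ are finite before extension of scalars. Finite index subgroups of $K$ are open.

By weak approximation, the eigenfunction extends to a vector-valued automorphic form on $D^\times$. A suitable coordinate is a non-zero locally constant $\overline\F_p$-valued eigenform which is unramified outside $\Sigma_0$. The choice of normalization of the Hecke action changes $\mathbf 1\oplus\bar\chi$ only by a twist by powers of $\omega$ and $\bar\chi$. Multiplying by a character of the reduced norm removes this twist. The central character is then $\bar\psi$, so $M\ne0$.
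\end{proof}

\subsection{Changing the type}

\begin{lem}\label{ihara}
Let $\q\in\Supp M(\ty)$ be good. Suppose that $\ty_v=\nr$ and $T(\varphi_v)\equiv(1+q_v)\gamma\pmod\q$, where $\gamma^2=\psi(\varphi_v)$. Then $\q$ remains in the support when $\ty_v$ is replaced by $\St(\gamma)$.
\end{lem}

\begin{proof}
Put $M_1=M(\ty)$. Define $M_2$ by taking at $v$ the Iwahori-invariant functions on which $w=\left(\begin{smallmatrix}0&1\\\varpi_v&0\end{smallmatrix}\right)$ acts as $-\gamma$. The types occurring at $v$ are $\nr$ and $\St(\gamma)$. Let $i:M_1\to M_2$ be dual to the trace, and let $j:M_2\to M_1$ be dual to $f\mapsto f-\gamma^{-1}wf$. Both $ij$ and $ji$ equal
\[
\lambda=1+q_v-\gamma^{-1}T(\varphi_v)\in\q.
\]

A function with $f=\gamma^{-1}wf$ is invariant under $\operatorname{SL}_2(F_v)$. By strong approximation it factors through the reduced norm. It is therefore killed by $h=T_u^2-(1+q_u)^2\psi(\varpi_u)$ for every $u\notin\Sigma$. By Lemma \ref{TW}(1) and Chebotarev, we can choose $u$ with $h\notin\q$. Thus $h$ kills $\operatorname{coker}j$.

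The $\Lambda$-dual of $i$ is, up to a unit, the map $j$ for the inverse characters, with the adjoint Hecke action. So $h$ kills its cokernel too. Hence there is a $\Lambda$-linear map $s:M_2\to M_1$ with $si=h$.

Put $N=\operatorname{coker}i$. The map $N\to M_1/\lambda M_1$ induced by $j$ has cokernel killed by $h$. By Proposition \ref{modular}(3), $N\otimes k(\q)\ne0$. If $am=i(m')$ with $0\ne a\in\Lambda$, then $a\,is(m)=ahm$, so $hm=is(m)$. Thus $h$ kills the $\Lambda$-torsion of $N$, and $\q$ lies in the support of the torsion-free quotient of $N$. By Proposition \ref{support}(1), $\q$ lies on a component of $\Supp M_2$ on which $\lambda=0$. A modular point of this component cannot be unramified at $v$, since $\pi_v$ is generic. Those which occur in $M_2$ therefore have type $\St(\gamma)$, and Proposition \ref{modular}(2) concludes.
\end{proof}

Fix a system $\ty$. Let $\Sigma(\ty)$ be the set of places $v\notin\Sigma_0$ with $\ty_v$ of the form $\PS(\xi)$. Put
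\[
\widetilde R=R[\alpha_v:v\in\Sigma(\ty)]\big/\big(\alpha_v^2-T(\varphi_v)\alpha_v+\chi(\varphi_v)\big).
\]
This ring acts on $M(\ty)$, with $\alpha_v$ acting as the double coset of $\operatorname{diag}(\varpi_v,1)$. On eigenforms, $\alpha_v$ is the coordinate $\alpha$ of \S\ref{types}. A prime of $\widetilde R$ is said to satisfy $\ty$ if it does so with $\alpha=\alpha_v$ for $v\in\Sigma(\ty)$. For $v\in\Sigma_0\setminus\Sigma_p$, the element $\zeta_1-\zeta_2$ is a unit, and \eqref{alpha} defines $\alpha$ in $R$.

\begin{prop}\label{change}
Let $\tilde\q$ be a prime of $\widetilde R$ which lies over a good prime $\q$ and satisfies $\ty$, where no $\ty_v$ is $\nr$. Suppose that $\q\in\Supp M(\ty')$, where $\ty'_v=\nr$ whenever $\rho(\q)$ is unramified at $v$. Then $\tilde\q\in\Supp M(\ty)$.
\end{prop}

\begin{proof}
The module $M/\varpi M$ does not depend on the character $\xi$ in a datum $\PS(\xi)$ or $\SC(\xi)$. If $p\in\q$, Proposition \ref{modular}(3) therefore lets us change $\xi$ while keeping $\q$ in the support. We call this a \emph{congruence}; the value $\xi=1$ is allowed. We first replace $\ty'_v$ by $\ty_v$, one place at a time, using Proposition \ref{modular}(2) to pass between data.

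\emph{Case} 1: $v\in\Sigma_0$. If $p\notin\q$, the two types agree. Otherwise they are related by a congruence.

\emph{Case} 2: $\rho(\q)$ is unramified at $v$, so that $\ty'_v=\nr$. For $\ty_v=\St(\gamma)$, apply Lemma \ref{ihara}. In the other cases the value of $\tr\Xi$ forces $p\in\q$. We reach $\PS(\xi)$ by a congruence from $\PS(1)$. For $\SC(\xi)$, both $1+q_v$ and $T(\varphi_v)$ lie in $\q$. Lemma \ref{ihara} gives $\St(\gamma)$, and we then use a congruence from $\SC(1)$.

\emph{Case} 3: $v\notin\Sigma_0$ and $\rho(\q)$ is ramified at $v$. If $p\notin\q$, the types agree. Otherwise $\Xi$ is a non-trivial unipotent matrix. Then $\q$ satisfies exactly one of $\nr$, $\St(\gamma)$, $\St(-\gamma)$, say $\St(\gamma)$. If $\ty'_v\neq\St(\gamma)$, a congruence to $\xi=1$ takes us to $\St(\gamma)$. If $\ty_v\neq\St(\gamma)$, a further congruence takes us to $\ty_v$.

Thus $\q\in\Supp M(\ty)$. If $p\notin\q$, then \eqref{alpha} determines the $\alpha_v$, and we are done.

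Suppose that $p\in\q$. Define $M'$ by replacing $\xi$ with $1$ at all $v\in\Sigma(\ty)$. Then $M'/\varpi\simeq M(\ty)/\varpi$ as $\widetilde R$-modules. Let $V\subset\Spec R$ be a component of $\Supp M'$ through $\q$. Modular points of a single system of types are dense in $V$. At $v\in\Sigma(\ty)$, their type is either $\nr$, in which case both roots $\alpha_v$ occur in $M'$, or $\St(\gamma_v)$, in which case $\alpha_v=\gamma_v$. Let $\widetilde V\subset\Spec\widetilde R$ be defined over $V$ by the equations $\alpha_v=\gamma_v$ at the Steinberg places. It is finite flat over $V$, so by density it lies in the support of $M'$. Since $q_v\equiv1\pmod p$, the two roots $\gamma_v$ and $q_v\gamma_v$ coincide at $\q$. Hence $\tilde\q\in\widetilde V$. Proposition \ref{support}(2), applied to a local factor of $\widetilde R$, now gives $M(\ty)\otimes k(\tilde\q)=M'\otimes k(\tilde\q)\ne0$.
\end{proof}

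\subsection{Patching at a good prime}
At an Eisenstein maximal ideal, we have no uniform bound for the ranks of the modules at Taylor--Wiles levels. We therefore pass to the limit in their multiplicities, and not in the modules themselves.

\begin{thm}\label{patch}
Let $\fc\subset\q$ be primes of $\widetilde R$. Suppose that $\q$ lies over a good prime, that $\fc$ satisfies $\ty$, and that $\q\in\Supp M(\ty)$. Then $\fc\in\Supp M(\ty)$.
\end{thm}

\begin{proof}
Let $M_0$ be the localization of $M(\ty)$ at the maximal ideal containing $\q$. Let $A$ be the normalization of $\widetilde R/\q$, with uniformizer $\varpi_A$. Put $\rho=\rho(\q)$, and take $r$ and $\sigma_1,\dots,\sigma_r$ from Lemma \ref{TW}.

\medskip
\emph{Step} I. \emph{Auxiliary levels.}
Choose sets $Q_n=\{u_{n,1},\dots,u_{n,r}\}$ of places outside $\Sigma$, with norms congruent to $1$ modulo $p^n$ and with $\Frob_{u_{n,i}}\to\sigma_i$ in $G$. Let $\Gamma_n$ be the analogue of $\Gamma_0$ for $\Sigma\cup Q_n$.

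Let $\mathcal F$ be the free profinite product of $\langle c\rangle$, the groups $G_{F_v}$ for $v\mid p$, and a free profinite group. The generators of the free group are $\varphi_v,\tau_v$ for $v\in\Sigma\setminus\Sigma_p$, elements $\tau_1,\dots,\tau_r$, and a finite set of generators of $\Gamma_0$. The group $\mathcal F$ is topologically finitely generated. Define $\mathcal F\to\Gamma_n$ in the evident way, sending $\tau_i$ to a generator of inertia at $u_{n,i}$ and choosing any lifts of the last set of generators. These maps all lift one map $\mathcal F\to\Gamma_0$. They are surjective by the Frattini argument.

Form the pseudo-deformation ring of $\mathcal F$ with determinant $\chi$, adjoin the $\alpha_v$ as before, and let $P$ be the relevant local factor. We view $\fc$ and $\q$ as primes of $P$. Choose $\varphi_{n,i}\in\mathcal F$ lifting Frobenius at $u_{n,i}$, and put
\[
f_n=\prod_{i=1}^r\Big(T(\varphi_{n,i})^2-(1+q_{u_{n,i}})^2\psi(\varphi_{n,i})\Big)\in P.
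\]
After passing to a subsequence, $f_n$ converges to some $f_\infty$. Since $\rho(\sigma_i)$ has distinct eigenvalues, $f_\infty\notin\q$.

Let $\Delta_n$ be the maximal $p$-quotient of the product of the multiplicative groups of the residue fields at $Q_n$. Define $M_n$ like $M_0$, taking at $Q_n$ the kernel of $a_{11}/a_{22}:U_0(Q_n)\to\Delta_n$. It is a $P$-module, and $\dim_\Lambda M_n/\m_PM_n\le d$ by Proposition \ref{GK}. It has the following properties.
\begin{enumerate}
\item[(a)] $M_n$ is free over $\Lambda[\Delta_n]$. The element $T(\tau_i)$ acts as $\delta_i+\delta_i^{-1}$, where $\delta_i$ generates the $i$-th factor of $\Delta_n$.
\item[(b)] Put $L_n=M_n/(\delta_1-1,\dots,\delta_r-1)$. There are $P$-linear $\Lambda$-maps in both directions between $L_n$ and $M_0^{2^r}$ whose two composites equal $f_n$.
\end{enumerate}
The triviality of the stabilizers and local-global compatibility give (a). For (b), work at one place $u$ at a time. The two degeneracy maps followed by the two traces give a $2\times2$ matrix, whose determinant is a unit times $T_u^2-(1+q_u)^2\psi(\varpi_u)$. Compose the traces with the adjugate matrix. The identities then hold on old forms. On Steinberg forms, both the traces and the corresponding factor of $f_n$ vanish.

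\medskip
\emph{Step} II. \emph{The limit ring.}
Put $I_n=\fc\cap\Ann_PM_n$. After passing to a subsequence, there is an ideal $I_\infty\subset\fc$ such that, for each $j$, we have $I_\infty+\m_P^j=I_n+\m_P^j$ for large $n$. Put $R_\infty=P/I_\infty$, and let $B$ be its completed local ring at $\q$. We claim:
\begin{equation}\label{claim}
\text{if }\dim B\ge r+2d,\text{ then }B\text{ is a domain of dimension }r+2d.
\end{equation}

Choose $y_0=y(g_0,h_0)$ of minimal valuation in $A$. The entries of \eqref{wiles} generate a finite type $R_\infty$-algebra $R'\subset R_\infty[1/y_0]$ which maps to $A$. This fixes a lattice in $\rho$. The representation over $R'$ satisfies the equations of the schemes $Y(\ty_v)$. Indeed, after multiplication by a power of $y_0$, these equations lie in every $I_n$.

Let $\cO'/\cO$ be the unramified extension with the same residue field as $A$. Map $R'\otimes_\cO\cO'[w,Z_v:v\in\Sigma]$ onto $A$ by $w\mapsto\varpi_A$ and $Z_v\mapsto0$, where each $Z_v$ is a generic traceless $2\times2$ matrix. Let $R''$ be the completion of this ring at the preimage of $\m_A$. It carries a continuous representation of $\mathcal F$. Let $B''$ be the completed local ring of $R''$ at $\ker(R''\to A)$. Then $B\to B''$ is faithfully flat, and
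\[
\dim B''\ge\dim B+3|\Sigma|+1.
\]

Let $R_p$ be the completed tensor product of $\cO'[[w]]$ and the fixed-determinant lifting rings of $\rho\bmod\m_A$ at the places $v\mid p$. By \cite[Corollary 5.4 and Theorem 5.6]{BIP}, each lifting ring is flat of relative dimension $3+3[F_v:\Q_p]$ and has normal special fibre. Hence $R_p/\varpi$ is normal \cite[\S7.5]{EGA}, and so is $R_p$. Put
\[
R_{\mathrm{loc}}=R_p\otimes_\cO\bigotimes_{v\in\Sigma\setminus\Sigma_p}\cO(Y(\ty_v)).
\]
By Lemma \ref{local}, this ring is $\cO$-flat with normal generic fibre and reduced special fibre. It is therefore normal. Conjugating the local representations by $1+Z_v$ gives a map $R_{\mathrm{loc}}\to R''$. Let $B_{\mathrm{loc}}$ be the completed local ring of $R_{\mathrm{loc}}$ at the kernel of its surjection onto $A$. By excellence it is a domain. Its dimension is $1+3|\Sigma|+3d$, and it has the same residue field as $B''$.

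We bound the relative tangent space of $B''$ over $B_{\mathrm{loc}}$. After scaling, a tangent vector is a homomorphism $R''\to A[\varepsilon]/(\varepsilon^2)$ which lifts $R''\to A$ and sends $R_{\mathrm{loc}}$ into $A$. It gives a cocycle $\phi$ on $\mathcal F$ with values in $\ad\rho$, which is a coboundary at each $v\in\Sigma$. If the class of $\phi$ over $k(\q)$ vanishes, all traces are constant. The vector is then determined by the images of the $Z_v$, which lie in $H^0(F_v,\ad\rho)$.

Fix $a$. For large $n$, the ideal $I_n$ maps to zero modulo $\varpi_A^a$. Hence $\tr\phi(g)\rho(h)\equiv0\pmod{\varpi_A^a}$ for all $g\in\ker(\mathcal F\to\Gamma_n)$ and all $h$. The $\rho(h)$ span a lattice in $M_2(k(\q))$. After multiplying $\phi$ by a fixed power of $\varpi_A$, we may therefore assume that, for every $a$, the cocycle $\phi\bmod\varpi_A^a$ factors through $\Gamma_n$ for large $n$.

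The tame relation at $u_{n,i}$ shows in the limit that $\phi(\tau_i)$ commutes with $\rho(\sigma_i)$. So it is a multiple of the traceless part of $\rho(\sigma_i)$. Let $\phi'$ be an integral cocycle on $G$ with values in $\ad\rho(1)$. Global reciprocity, applied to $\phi\cup\phi'$, gives
\[
\sum_i\varepsilon_{n,i}\tr\big(\phi(\tau_i)\phi'(\Frob_{u_{n,i}})\big)\equiv0\pmod{\varpi_A^a}
\]
with units $\varepsilon_{n,i}$. By Lemma \ref{TW}, we can choose $\phi'$ such that $\tr\phi'(\sigma_j)\rho(\sigma_j)\ne0$ for exactly one prescribed $j$. Letting $n$ and then $a$ tend to infinity gives $\phi(\tau_j)=0$. Hence $\phi$ factors through $\Gamma_0$. Its class lies in the group $H^1_{\mathrm{str}}\subset H^1(G,\ad\rho)$ of classes which are trivial at $\Sigma$.

The Greenberg--Wiles formula, which holds over $k(\q)$ by passage to the limit from finite coefficients, gives
\[
\dim H^1_{\mathrm{str}}+\sum_{v\in\Sigma}\dim H^0(F_v,\ad\rho)=r-d.
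\]
So $B''$ is a quotient of the domain $B_{\mathrm{loc}}[[X_1,\dots,X_{r-d}]]$, which has dimension $r+2d+3|\Sigma|+1$. If $\dim B\ge r+2d$, this quotient map is an isomorphism. Since $B\subset B''$, we obtain \eqref{claim}.

\medskip
\emph{Step} III. \emph{A limit multiplicity.}
The ring $P/\Ann M_0$ is $\cO$-flat of dimension $1+2d$. Choose $z_0\in\m_P\setminus\q$ and $z_1,\dots,z_{2d}\in\q$ which form a system of parameters for it, with $\varpi$ among them. By Proposition \ref{support}(3), any powers of these elements form an $M_0$-regular sequence, in any order.

Let $0\to N'\to N\to N''\to0$ be an exact sequence of $\Lambda$-modules of dimension at most $d$ with a commuting $P$-action. For $h,h'\in P$ we have
\begin{equation}\label{add}
e(hh'N)\le e(hN')+e(h'N''),\qquad e(hN)\ge e(hN')+e(hN'').
\end{equation}
For a finite $P$-module $X$ killed by a power of $\q$, define
\[
\mu(X)=\inf_{h\notin\q}\ \limsup_{a\to\infty}\ \frac1a\ \limsup_{n\to\infty}\ e\big(h\cdot(M_n\otimes_PX/z_0^aX)\big)\in[0,\infty].
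\]
By \eqref{add}, an exact sequence $X'\to X\to X''\to0$ gives $\mu(X'')\le\mu(X)\le\mu(X')+\mu(X'')$. Also $\mu(X)=0$ if $X_\q=0$. Hence $\mu(X)$ depends only on $X_\q$, and $\mu$ is a subadditive function on $P_\q$-modules of finite length.

The module $X/z_0^aX$ is finite. So $\mu(X)=\mu(X/I_\infty X)$, and $f_n$ acts on $M_n\otimes X/z_0^aX$ as $f_\infty$ for large $n$.

\medskip
\emph{Step} IV. \emph{There is a constant $C$ such that $\mu(B/\m_B^{Ck})\ge k^{r+2d}$ for all $k\ge1$.}

Fix $k$ and $a$. Put $\mathbf z=(z_0^a,z_1^k,\dots,z_{2d}^k)$ and
\[
N_n=M_n/(\mathbf z,(\delta_1-1)^k,\dots,(\delta_r-1)^k).
\]
Let $\varpi^b$ be the power of $\varpi$ in $\mathbf z$, and let $\mathbf z'$ be the rest of the sequence. By (a), for large $n$ the module $M_n/(\varpi^b,(\delta_i-1)^k)$ has a filtration with $k^r$ graded pieces isomorphic to $L_n/\varpi^b$. By (b) and regularity on $M_0$, the element $f_n$ kills the Koszul homology $H_1(\mathbf z',L_n/\varpi^b)$. So $N_n$ has a filtration whose $k^r$ pieces are quotients of $L_n/\mathbf z$ by submodules killed by $f_n^{k^r}$. Also, $M_0/\mathbf z$ has a filtration with $k^{2d}$ pieces which surject onto $\bar M_a:=M_0/(\q,z_0^a)$. By \eqref{add} and (b), every $h\in P$ satisfies
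\begin{equation}\label{lower}
e(hN_n)\ge k^r\,e\big(hf_n^{k^r}(L_n/\mathbf z)\big)\ge k^r\,e\big(hf_n^{k^r+1}(M_0/\mathbf z)\big)\ge k^{r+2d}\,e\big(hf_n^{k^r+1}\bar M_a\big).
\end{equation}

Choose $h_1\notin\q$ and $j$ such that $h_1\q^j\subset(z_1,\dots,z_{2d})+\Ann M_0$. Then $f_nh_1\q^j$ kills $L_n/(z_1,\dots,z_{2d})$. With $k'=(r+2d)k$, it follows that $(f_nh_1)^{k'}\q^{jk'}$ kills $N_n$. So $(f_nh_1)^{k'}N_n$ is a quotient of $M_n/(\q^{jk'},z_0^a)$. For $h\notin\q$ and large $n$, \eqref{lower} now gives
\[
e\big(h\cdot M_n/(\q^{jk'},z_0^a)\big)\ge k^{r+2d}\,e(h'\bar M_a),\qquad h'=h\,h_1^{k'}f_\infty^{k'+k^r+1}\notin\q.
\]

By Proposition \ref{support}(2), the quotient of $M_0/\q$ by its $z_0$-power torsion has dimension $d+1$. Its reduction modulo $z_0$ therefore has dimension $d$, by the argument for \eqref{triv}. It follows that $e(\bar M_a)\ge a$. Hence $e(h'\bar M_a)\ge a-e(M_0/(\q,h'))$, and the last term is independent of $a$. This proves the assertion with $C=j(r+2d)$.

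\medskip
\emph{Step} V. \emph{Conclusion.}
The element $T(\tau_i)-2$ lies in $\fc$ and acts on $M_n$ as $\delta_i^{-1}(\delta_i-1)^2$. So, for any ideal $J\supset\fc$, the module $M_n/J$ has a filtration by $2^r$ quotients of $L_n/J$. Take $J=(\q,z_0^a)$. Then (b) and \eqref{add} give
\[
\mu(k(\q))\le4^r\,e(M_0/(\q,z_0))<\infty.
\]
By subadditivity, $\mu(B/\m_B^k)=O(k^{\dim B})$. Step IV gives $\dim B\ge r+2d$. By \eqref{claim}, $B$ is a domain of dimension $r+2d$.

Suppose that some $g\in\Ann M_0$ is not in $\fc$. Then $g\in\q$, and there is a one-dimensional prime $\fr$ of $B$ which contains $\fc$ but not $g$. By (b), $f_ng$ kills $L_n$. Hence $(f_ng)^{2^r}$ kills $M_n/\fc$. For every quotient $X$ of $B/\fr$ of finite length, we deduce
\[
\mu(X)=\mu(X/g^{2^r}X)\le\operatorname{length}\big(B/(\fr,g^{2^r})\big)\cdot\mu(k(\q)).
\]
This bound is independent of $X$. Lemma \ref{filt} then gives $\mu(B/\m_B^k)=O(k^{r+2d-1})$, contradicting Step IV. Thus $\Ann M_0\subset\fc$.
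\end{proof}

\subsection{Proofs of the main results}

\begin{thm}\label{all}
Every irreducible component of $\Spec R$ is modular.
\end{thm}

\begin{proof}
We use induction on $\Sigma\supset\Sigma_0$, and write $R_\Sigma$ for $R$. Let $\Sigma_0\subset\Sigma'\subsetneq\Sigma$. By the induction hypothesis and Proposition \ref{modular}(1), $\Spec R_{\Sigma'}$ is a union of modular components of $\Spec R_\Sigma$. Each of them has a modular point unramified outside $\Sigma'$.

By Proposition \ref{seed}, some component is modular. Suppose that not all are. By Proposition \ref{good}, there is a good prime $\q$ lying on a modular component and on a non-modular component $V(\p)$. By the first paragraph, $\rho(\p)$ is ramified at every $v\in\Sigma\setminus\Sigma_0$. By Lemma \ref{local}, $\p$ satisfies a system $\ty$ in which no type is $\nr$. Lift $\p\subset\q$ to primes $\fc\subset\tilde\q$ of $\widetilde R$ which satisfy $\ty$.

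The prime $\q$ lies on a component having a modular point which is unramified at every $v\notin\Sigma_0$ where $\rho(\q)$ is unramified. If $\Sigma$ contains such a place, this follows from the first paragraph. Otherwise it holds by the choice of $\q$. So Proposition \ref{change} applies and gives $\tilde\q\in\Supp M(\ty)$. Theorem \ref{patch} gives $\p\in\Supp M(\ty)$. By Proposition \ref{modular}(2), $V(\p)$ is modular, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{all} and Proposition \ref{modular}(1), every component has dimension $1+2d$ and contains a regular point of characteristic zero. By Theorem \ref{structure}(3), $R$ is Gorenstein, so it has no embedded primes. It is therefore reduced and $\cO$-flat.

Choose a modular point on each component. These points transfer to $D$, because they are supercuspidal above $p$. They all occur at level $U^p$ once $U_v$ is small for $v\in\Sigma\setminus\Sigma_p$. By Proposition \ref{modular}(2), the surjection $R\to\T_\psi(U^p)_\m$ then has nilpotent kernel. Since $R$ is reduced, it is an isomorphism.
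\end{proof}

\begin{rem}
Under the tame hypotheses of \cite{Zh1}, we have $q_v\equiv1\pmod p$ for $v\in\Sigma\setminus\Sigma_p$. Every type then occurs in a datum $\PS(\xi)$, possibly with $\xi=1$. So every component is also pro-modular at the Iwahori levels with characters used in that paper.
\end{rem}

\begin{proof}[Proof of Corollary \ref{B}]
Pro-modularity follows from Theorem \ref{A}. By obstruction theory, $R_x$ is a quotient of $\cO[[X_1,\dots,X_g]]$ by $g-2d$ elements. So each component has dimension at least $1+2d$, and $R_x$ is a complete intersection if its dimension is $1+2d$. If the representation at a prime $\p$ of $R_x$ is irreducible, then $\dim R_x/\p\le\dim R/(\p\cap R)\le1+2d$, by \cite[Corollary 2.3.6]{Pan} and \cite[\S3.2]{Zh1}. This gives the dimension formula and the criterion. Finally, $\dim R_x^{\mathrm{rd}}\le1+\delta_F+m$ for every totally real $F$, by \cite[\S3.1]{Zh1}.
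\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
After a twist and an enlargement of $E$, the representation $\rho$ defines a prime $\q$ with $R/\q=\cO$, for suitable $\Sigma$ and $\chi$. By Theorem \ref{A} and Proposition \ref{modular}(3), $\dim_\Lambda M/\q M=d+1$ at small tame level. The $\varpi$-power torsion of $M/\q M$ has dimension at most $d$. So its $\cO$-torsion free quotient is non-zero and has dimension $d$ modulo $\varpi$. This quotient is dual to the unit ball of the eigenspace.
\end{proof}

\begin{thebibliography}{BHHMS}

\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[BIP]{BIP} G. B\"ockle, A. Iyengar and V. Pa\v sk\=unas, \emph{On local Galois deformation rings}, Forum Math. Pi 11 (2023).

\bibitem[BHHMS]{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. 234 (2023).

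\bibitem[Bru]{Bru} A. Brumer, \emph{On the units of algebraic number fields}, Mathematika 14 (1967).

\bibitem[BH]{BH} C. Bushnell and G. Henniart, \emph{The local Langlands conjecture for $\GL(2)$}, Springer, 2006.

\bibitem[Deo]{Deo} S. V. Deo, \emph{On density of modular points in pseudo-deformation rings}, Int. Math. Res. Not. (2023).

\bibitem[DPS]{DPS} G. Dospinescu, V. Pa\v sk\=unas and B. Schraen, \emph{Infinitesimal characters in arithmetic families}, arXiv:2012.01041.

\bibitem[DT]{DT} A. Dotto and J. A. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.

\bibitem[EP]{EP} M. Emerton and V. Pa\v sk\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem[GN]{GN} T. Gee and J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).

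\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES 24 (1965).

\bibitem[Har]{Har} R. Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. 84 (1962).

\bibitem[How]{How} S. Howe, \emph{The $p$-adic Jacquet--Langlands correspondence and a question of Serre}, Compos. Math. 158 (2022).

\bibitem[Maz]{Maz} B. Mazur, \emph{Deforming Galois representations}, in: Galois groups over $\Q$, Springer, 1989.

\bibitem[NT]{NT} J. Newton and J. A. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[OAI]{OAI} OpenAI, \emph{Unrestricted pro-modularity at the prime two}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[Pan]{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).

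\bibitem[PQ]{PQ} V. Pa\v sk\=unas and J. Quast, \emph{Infinitesimal characters and Lafforgue's pseudocharacters}, arXiv:2505.03544.

\bibitem[Rap]{Rap} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).

\bibitem[Sen]{Sen} S. Sen, \emph{An infinite dimensional Hodge--Tate theory}, Bull. Soc. Math. France 121 (1993).

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. 95 (1996).

\bibitem[Shi]{Shi} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).

\bibitem[SW]{SW} C. Skinner and A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).

\bibitem[Sor]{Sor} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

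\bibitem[Sta]{Sta} R. Stanley, \emph{Linear Diophantine equations and local cohomology}, Invent. Math. 68 (1982).

\bibitem[Swa]{Swa} I. Swanson, \emph{Linear equivalence of ideal topologies}, Math. Z. 234 (2000).

\bibitem[Tay1]{Tay1} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).

\bibitem[Tay2]{Tay2} R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. II}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Ven]{Ven} O. Venjakob, \emph{On the structure theory of the Iwasawa algebra of a $p$-adic Lie group}, J. Eur. Math. Soc. 4 (2002).

\bibitem[WE]{WE} C. Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).

\bibitem[Zh1]{Zh1} X. Zhang, \emph{On the pro-modularity in the residually reducible case for some totally real fields}, arXiv:2411.18661.

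\bibitem[Zh2]{Zh2} X. Zhang, \emph{On the Fontaine--Mazur conjecture for $p=3$}, arXiv:2412.06812.

\bibitem[Zh3]{Zh3} X. Zhang, \emph{Modular points and dimensions of Eisenstein deformation spaces}, arXiv:2512.21249.

\end{thebibliography}

\end{document}
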